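\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\bPsi}{\boldsymbol\Psi}

\title{Stochastic Yang--Mills in three dimensions\\ without counterterms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Langevin dynamic of non-abelian Yang--Mills theory on the three-dimensional torus, with the noise smoothed by a power of the resolvent of the covariant heat operator. This is a parabolic form of the continuum regularisation of Bern, Halpern, Sadun and Taubes. We prove the following.
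\begin{enumerate}
\item The regularised equation is classically well-posed and exactly gauge covariant in law.
\item As the cut-off is removed, its local solutions and their regularised Wilson loops converge in probability, with no counterterm.
\item The limit is the gauge covariant solution that Chandra, Chevyrev, Hairer and Shen obtained by mollification and mass renormalisation.
\end{enumerate}
No Feynman diagram is evaluated. The divergences are shown to cancel by the small noise and injectivity argument that Bruned, Gabriel, Hairer and Zambotti introduced for geometric stochastic heat equations.
\end{abstract}

\tableofcontents

\section{Introduction}

Three-dimensional Yang--Mills theory is expected to need no renormalisation if its ultraviolet cut-off respects gauge symmetry. This article proves such a statement for the Langevin dynamic. Let $G\subset U(N)$ be a compact connected Lie group whose Lie algebra $\g$ carries an invariant scalar product, and let $\xi$ be a $\g^3$-valued white noise on $\R\times\T^3$. In the DeTurck gauge, the dynamic reads
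\begin{equation}\label{e:SYM}
\partial_tA=\Delta A+\N(A)+\xi,\qquad
\N(A)_i=[A_j,2\partial_jA_i-\partial_iA_j+[A_j,A_i]],
\end{equation}
with summation over $j\in\{1,2,3\}$. Formally, it is covariant in law under the gauge transformations $A^g=\Ad_gA-(dg)g^{-1}$. We look for approximations of \eqref{e:SYM} with three properties.
\begin{enumerate}
\item Each of them is classically well-posed and gauge covariant in law.
\item No counterterm is added and no parameter is tuned.
\item They converge when the cut-off is removed.
\end{enumerate}

The constructions of \cite{CCHS2,CCHS3} give up covariance at the level of the approximation. The noise is mollified and a mass term is added, whose value is adjusted to restore the symmetry in the limit. Chevyrev and Shen \cite{CS3} showed that only one value does so.

Approximations with the first two properties go back to the 1980s. One is the lattice Langevin dynamic. Another is the scheme of Bern, Halpern, Sadun and Taubes \cite{BHST1,BHST2}, who apply a function of the covariant Laplacian to $\xi$ and verify at one loop that no mass is generated. The third property is known for lattice dynamics in two dimensions \cite{CS2}, and in three dimensions for $G=U(1)$ \cite{CQS}. For non-abelian groups in three dimensions it has not, to our knowledge, been proved for any covariant approximation. Identifying such limits is one of the motivations given in \cite{CS3}, and the lattice case is recorded as open in \cite{CS3,CQS}.

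We establish all three properties for the scheme of \cite{BHST1,BHST2}, with the covariant heat operator in place of the covariant Laplacian. Set
\[
\mathcal L_A=\partial_t-\Delta-V_A,\qquad V_A\Phi=[A_j,2\partial_j\Phi+[A_j,\Phi]],
\]
fix an integer $n\ge2$, and consider
\begin{equation}\label{e:reg}
\partial_tA=\Delta A+\N(A)+(1+\eps^2\mathcal L_A)^{-n}\xi,\qquad A(0)=a.
\end{equation}
The inverse is taken with vanishing initial data, see \eqref{e:system}.

\subsection{Informal overview of the argument}

The regulator in \eqref{e:reg} depends on the solution, so this is not an equation driven by a mollified noise. We rewrite it as a Yang--Mills field coupled to $n$ adjoint fields of mass $\eps^{-1}$, as in Pauli--Villars regularisation. After BPHZ renormalisation, the heavy fields disappear as $\eps\to0$. However, this renormalisation adds a large matrix of counterterms that is absent from \eqref{e:reg}. By moving a self-consistently chosen part of that matrix into the linear operator, we reduce the discrepancy to a single number $\mu_\eps$, a mass for the light field. Power counting only gives $\mu_\eps=O(\eps^{-3/2})$.

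To show that $\mu_\eps$ converges we use the key idea of \cite[Sec.~3]{BGHZ}. Suppose that an approximation has an exact symmetry and that its BPHZ renormalised version converges. The small noise limit then forces the symmetry breaking part of the counterterm to be bounded, and injectivity of the law leaves it only one accumulation point. In our case there is no symmetric counterterm, so the argument controls all of $\mu_\eps$.

Small noise limits were already used in \cite{CCHS3} to bound constants for the mollified equation. Identifying the limit of a covariant approximation by a uniqueness theorem is the strategy of \cite{CS2}, and detecting a mass with a non-contractible Wilson loop goes back to \cite{CS2,CS3}. The new ingredients are the treatment of the regulator through heavy fields and the reduction to a single mass.

\subsection{Formulation of main result}

We assume that $\g$ is simple. For a general compact group, the equations split along the simple ideals and the centre, on which they are linear. Let $\xi^\delta=\chi^\delta*\xi$ be a parabolic mollification of $\xi$, with $\chi$ supported at positive times and invariant under signed permutations of the spatial coordinates. Write $\F_s$ for the flow of $\partial_su=\Delta u+\N(u)$, and $W_\ell$ for the trace of the holonomy around a smooth loop $\ell$. The regularised Wilson loops of \cite{CG,CC,CCHS3} are the gauge invariant functions $W_\ell\circ\F_s$. They are set to $0$ if the solution or the flow has exploded. We use the following result.

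\begin{theorem}[{\cite[Thms~1.7, 1.9]{CCHS3}, \cite[Sec.~1]{CS3}}]\label{t:known}
Let $C^\delta_{\rm YM}$ be the BPHZ mass of \eqref{e:SYM}. For $\mu\in\R$ and smooth $a$, the solutions of
\begin{equation}\label{e:moll}
\partial_tA=\Delta A+\N(A)+(C^\delta_{\rm YM}+\mu)A+\xi^\delta,\qquad A(0)=a,
\end{equation}
converge in probability, up to explosion, to a process $A^\mu(\cdot\,;a)$. The convergence holds in a space of distributions on which $\F_s$ is locally defined and continuous. The probability of explosion before time $t$ is $O(t^k)$ for every $k$, uniformly for $a$ bounded in $\C^3$.

There is a value $\check C$ of $\mu$ for which this process is gauge covariant. If $\mu\ne\check C$, there exist $c,\beta>0$, a loop $\ell$ and a smooth $g$ such that, for every small $t$, some smooth $a$ with $\|a\|_{\C^3}\le1/c$ satisfies
\begin{equation}\label{e:CS}
\big|\E W_\ell(\F_{t^\beta}A^\mu(t;a))-\E W_\ell(\F_{t^\beta}A^\mu(t;a^g))\big|\ge ct^2.
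\end{equation}
\end{theorem}

Let $A=A^{\check C}$. Its lifetime $T_\star>0$ is defined in Section~\ref{s:map}, and does not depend on $n$.

\begin{theorem}\label{t:main}
Let $n\ge2$ and let $a$ be smooth.
\begin{enumerate}
\item For every $\eps>0$, equation \eqref{e:reg} has a unique maximal solution $A^\eps$ with values in $\C^{5/2}$. Solutions with gauge equivalent smooth initial conditions can be coupled so that they remain gauge equivalent until one of them explodes.
\item Let $t>0$ and $\alpha<-\frac12$. On the event $\{t<T_\star\}$, the probability that $A^\eps$ explodes by time $t$ tends to $0$, and $A^\eps(t)\to A(t)$ in probability in $\C^\alpha(\T^3)$ as $\eps\to0$.
\item Let $t,s>0$. On the event that $t<T_\star$ and $\F_sA(t)$ exists, $\F_sA^\eps(t)\to\F_sA(t)$ in probability in $\C^1$. In particular, all regularised Wilson loops converge on this event.
\end{enumerate}
\end{theorem}

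\begin{remark}
Part 2 constructs the gauge covariant solution without any reference to $C^\delta_{\rm YM}$ or $\check C$. It also shows that the limit is independent of $n$.
\end{remark}

\begin{remark}
The theorem says nothing about global existence. It also does not cover the lattice dynamic, or the purely spatial regulator $(1-\eps^2\Delta_A)^{-n}$ of \cite{BHST1,BHST2}. The time derivative in $\mathcal L_A$ is what allows us to treat the regulator as a parabolic system.
\end{remark}

\subsection{Structure of the article}

Section~\ref{s:BPHZ} shows that \eqref{e:reg} is close to the BPHZ solution of \eqref{e:SYM} with mass $\mu_\eps$, whenever this mass is bounded. Section~\ref{s:sym} uses gauge symmetry to prove that $\mu_\eps$ converges. Section~\ref{s:proof} contains the proof of Theorem~\ref{t:main}. Two estimates on Feynman integrals are postponed to Section~\ref{s:Feyn}.

Throughout, space-time carries the parabolic scaling, so that its dimension is $5$. We write $P$ for the heat kernel and $\mathbf 1_+$ for the indicator of $\{t>0\}$, and we fix a small $\kappa>0$. We work on a bounded time interval. Implicit constants are independent of $\eps$ and $\delta$, unless $\eps$ is said to be fixed.

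\section{The BPHZ solution}\label{s:BPHZ}

\subsection{The regularised system}

We insert an amplitude $\sigma$ in front of the noise. The meaning of \eqref{e:reg} is the case $\sigma=1$ of
\begin{equation}\label{e:system}
\begin{aligned}
(\partial_t-\Delta)A&=\N(A)+\eps^{-2}\Phi_n,\\
(\mathcal L_A+\eps^{-2})\Phi_1&=\sigma\xi,\\
(\mathcal L_A+\eps^{-2})\Phi_k&=\eps^{-2}\Phi_{k-1}\qquad(2\le k\le n),
\end{aligned}
\end{equation}
with $A(0)=a$ and $\Phi_k(0)=0$. Let $Z$ solve $(\partial_t-\Delta+\eps^{-2})Z=\sigma\xi$ with $Z(0)=0$. It has continuous paths in $\C^{-3/5}$, and is the limit in that space of its analogue driven by $\xi^\delta$.

\begin{lemma}\label{l:classical}
Fix $\eps$. The system \eqref{e:system} has a unique maximal solution with continuous paths in $\mathcal E=\C^{5/2}\times\C^{-3/5}\times(\C^{6/5})^{n-1}$. It is adapted and depends continuously on $Z$. On bounded time intervals, its norm in $\mathcal E$ is controlled by the norm of $Z$ and the supremum norms of $A$ and $\Phi_n$. The same holds with $\xi^\delta$ in place of $\xi$.
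\end{lemma}

\begin{proof}
The terms other than the noise and the heat operator define a locally Lipschitz map from $\mathcal E$ to $\C^{6/5}\times\C^{-8/5}\times(\C^{-3/5})^{n-1}$. Each component loses less than two derivatives, so Picard iteration applies after subtracting $Z$ from $\Phi_1$.

Suppose that $A$ and $\Phi_n$ are bounded. Since $\N(A)$ is affine in $\partial A$, the singular Gronwall lemma bounds $A$ in $\C^{9/5}$. As $\frac95>\frac85$, the linear equations for the $\Phi_k$ then give the required bounds on them. Inserting these in the first equation bounds $A$ in $\C^{5/2}$.
\end{proof}

With $X=(X^0,\dots,X^n)=(A,\Phi_1,\dots,\Phi_n)$, the system becomes
\begin{equation}\label{e:vector}
(\partial_t-\Delta+\eps^{-2}M)X=F(X)+\sigma\xi e_1.
\end{equation}
Here $F^0=\N(A)$ and $F^k=V_A\Phi_k$, while $(MX)^0=-X^n$, $(MX)^1=X^1$ and $(MX)^k=X^k-X^{k-1}$ for $k\ge2$. We write $Q$ for the quadratic part of $F$, and also for that of $\N$. The matrix $M$ has eigenvalues $0$ and $1$. The first is simple, with spectral projection $\Pi_0=e_0(e_0+\dots+e_n)^\top$.

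\subsection{Construction of the regularity structure}

Fix $r_0>0$ so small that, for every complex matrix $E$ with $|E|\le r_0$, the matrix $M+E$ has one simple eigenvalue $\lambda(E)$ in $\{|z|<\frac14\}$ and the rest of its spectrum in $\{|z-1|<\frac14\}$. Let $\Pi(E)$ be the spectral projection for $\lambda(E)$, and put
\[
M_E=M+E-\lambda(E)\Pi(E).
\]
Integrating the resolvent over $\{|z-1|=\frac12\}$ shows that $e^{-sM_E}-\Pi(E)$ and its derivatives in $s$ are $O(e^{-s/2})$. The Green's function of $\partial_t-\Delta+\eps^{-2}M_E$ therefore splits into a light and a heavy part:
\[
P^E(t,x)=e^{-tM_E/\eps^2}P(t,x)=\Pi(E)P+\eps^\kappa H.
\]
Here $H=f(t)P$ with $|t^jf^{(j)}(t)|\lesssim t^{-\kappa/2}$ for all $j\ge0$. Moreover, the off-diagonal entries of $e^{-sM_E}$ vanish at $s=0$. Hence, on bounded sets and uniformly in $E$,
\begin{equation}\label{e:kernel}
|\partial^{\mathbf m}H(z)|\lesssim|z|^{-3-\kappa-|\mathbf m|},\qquad
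|\partial^{\mathbf m}P^E_{kl}(z)|\lesssim\eps^{-\theta}|z|^{-3+\theta-|\mathbf m|}.
\end{equation}
The second bound holds with $\theta=0$ for all entries, and with any $\theta\in[0,2]$ if $k\ne l$.

Let $K$ be the truncation of $P$ used in \cite{CCHS3}. It is compactly supported, non-anticipative, invariant under signed permutations, and annihilates polynomials of low degree. We obtain a truncation $K_H$ of $H$ with the same properties by multiplying $H$ by a fixed cut-off function and removing its moments with fixed test functions. This operation is linear, and $H-K_H$ is smooth uniformly in $\eps$ and $E$. Set $K^E=\Pi(E)K+\eps^\kappa K_H$, which is holomorphic in $E$. A dyadic decomposition of \eqref{e:kernel} gives
\begin{equation}\label{e:Fourier}
\widehat K^E(0)=0,\qquad|\widehat K^E_{kl}(q)|\lesssim\eps^{-\theta}\langle q\rangle^{-2-\theta}
\end{equation}
for the same values of $\theta$, where $\langle q\rangle=1+|q|$ with the parabolic norm.

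We use the regularity structure associated in \cite{BHZ} to nonlinearities of the form $X\partial X+X^3+X+\xi$. The noise $\Xi$ has degree $-\frac52-\kappa$. For each component of the system there are edge types for $K$ and for the entries of $K_H$, all of degree $2-\kappa$. Write $\D^{\gamma,\eta}$ for the spaces of modelled distributions of \cite[Sec.~6]{Hai}, singular at the initial time. We rely on three results.

\begin{itemize}
\item[(R1)] \cite[Thms~2.15, 2.31]{CH}. If all trees with at least two noises have degree larger than $-\frac52$, the BPHZ models of $\xi^\delta$ converge in every $L^p$ as $\delta\to0$. The moments of their norms depend on the kernels only through the constants in bounds such as the first one in \eqref{e:kernel}. In our case the lowest such degree is $-2-4\kappa$.

\item[(R2)] \cite{BCCH}. For $\delta>0$, the reconstruction of a solution of the abstract equation solves the classical equation with the counterterm $\sum_\tau c(\tau)\Upsilon[\tau]/S(\tau)$. The sum runs over trees of negative degree. Here $c$ is the BPHZ character, $\Upsilon[\tau]$ is the elementary differential of the nonlinearity, and $S(\tau)$ is a symmetry factor.

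\item[(R3)] \cite[Secs~6, 7]{Hai}, \cite[Lem.~4.12]{GH}. Let $\alpha_i$ denote regularities of sectors. The product maps $\D^{\gamma_1,\eta_1}\times\D^{\gamma_2,\eta_2}$ to $\D^{\gamma,\eta}$, with
\[
\gamma=(\gamma_1+\alpha_2)\wedge(\gamma_2+\alpha_1),\qquad\eta=(\eta_1+\alpha_2)\wedge(\eta_2+\alpha_1)\wedge(\eta_1+\eta_2).
\]
If $\gamma>0$ and $\eta\wedge\alpha>-2$, the lifts $\mathcal P_P$ and $\mathcal P_H$ of convolution with $P$ and $H$ map $\D^{\gamma,\eta}$ to $\D^{\gamma+2-\kappa,(\eta\wedge\alpha)+2-\kappa}$. Lowering the last exponent by $2\theta$ gains a factor $T^\theta$ on time intervals of length $T$. If $\eta\wedge\alpha\le-2$, the mapping property persists provided that one supplies a distribution in $\C^{\eta\wedge\alpha}$ which vanishes for $t<0$ and equals the reconstruction for $t>0$. All these maps are locally Lipschitz in the model. Their constants are polynomial in its norm, and depend on the kernels only through \eqref{e:kernel}.
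\end{itemize}

\subsection{Renormalisation}

\begin{lemma}\label{l:counter}
Consider the system with kernel $K^E$, noise $\sigma\xi^\delta e_1$ and nonlinearity $F(X)+DX$, where $D$ is any matrix. Its counterterm is $C^\delta(E,\sigma)X$, where
\[
C^\delta(E,\sigma)=\sigma^2C_2^\delta(E)+\sigma^4C_4^\delta(E)
\]
is an $(n+1)\times(n+1)$ matrix independent of $D$. For fixed $\eps$, the $C_j^\delta(E)$ converge as $\delta\to0$. Their limits $C_j(E)$ are holomorphic in $E$ and satisfy $|C_j(E)|\lesssim\eps^{-3/2}$.
\end{lemma}

The proof is given in Section~\ref{s:counter}. We write $C(E,\sigma)$ for the limit, and now choose $E$ so that it generates its own counterterm.

\begin{proposition}\label{p:self}
For $\eps$ small and $\sigma\in[0,1]$, there exist a real matrix $E=E_\eps(\sigma)$ with $|E|\lesssim\eps^{1/2}$ and a number $\mu_\eps(\sigma)$ such that \eqref{e:vector} is equivalent to
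\begin{equation}\label{e:rewritten}
(\partial_t-\Delta+\eps^{-2}M_E)X=F(X)+C(E,\sigma)X+\mu_\eps(\sigma)\Pi(E)X+\sigma\xi e_1.
\end{equation}
Furthermore, there is a real polynomial $p_\eps$ of degree at most $23$ with
\begin{equation}\label{e:Taylor}
p_\eps(0)=0,\qquad\sup_{\sigma\in[0,1]}|\mu_\eps(\sigma)-p_\eps(\sigma)|\lesssim\eps.
\end{equation}
\end{proposition}

\begin{proof}
Let $\sigma$ be complex with $|\sigma|\le c\eps^{-1/8}$. For $c$ small, Lemma~\ref{l:counter} shows that $E\mapsto\eps^2C(E,\sigma)$ maps the ball of radius $r_0$ into the ball of radius $r_0/8$. By Cauchy's estimate, it is a contraction on the ball of radius $r_0/2$. Its fixed point $E_\eps(\sigma)$ is holomorphic in $\sigma$, is real for real $\sigma$, and is $O(\eps^{1/2}(|\sigma|^2+|\sigma|^4))$.

Set $\mu_\eps(\sigma)=-\eps^{-2}\lambda(E_\eps(\sigma))$. Then $\eps^{-2}(M_E-M)=C(E,\sigma)+\mu_\eps\Pi(E)$, which gives \eqref{e:rewritten}. The function $\mu_\eps$ vanishes at $0$ and is $O(\eps^{-2})$ on the disc of radius $c\eps^{-1/8}$. On $[0,1]$, it therefore differs from its Taylor polynomial of degree $23$ by $O(\eps^{-2}\eps^{24/8})$.
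\end{proof}

\subsection{The solution map}\label{s:map}

From now on $E=E_\eps(\sigma)$. The discontinuity of the noise at time $0$ requires some input besides the model, as in \cite[Sec.~5]{CCHS3}. Fix a time $t$. For $P_1,P_2,P_3$ ranging over $P$ and the entries of $H$, set
\begin{gather*}
\Psi_i=P_i*(\mathbf 1_+\xi),\qquad\omega=\Psi_1\otimes\partial\Psi_2,\qquad Y=P_3*\omega,\\
\tilde\omega(s)=\mathbf 1_{s>0}\,e^{s\Delta}\Psi_1(t)\otimes\partial e^{s\Delta}\Psi_2(t).
\end{gather*}
We call \emph{data} the BPHZ model together with
\[
\mathbf 1_+\xi\in\C^{-5/2-\kappa},\quad\omega,\tilde\omega\in\C^{-2-4\kappa},\quad\Psi_i(t)\in\C^{-1/2-2\kappa},\quad Y(t)\in\C^{-5\kappa}.
\]

\begin{lemma}\label{l:data}
The data built from $\xi^\delta$ converge in probability as $\delta\to0$. The norms of the limit have moments of all orders, bounded uniformly in $\eps$, $E$ and $t$.
\end{lemma}

This is proved in Section~\ref{s:data}. Every component of the data is homogeneous in the noise. Hence there is a random variable $\rho_\eps$, with uniformly bounded moments, such that for $\sigma\le1$ the data of $\sigma\xi$ lie within distance $\sigma\rho_\eps$ of the data of the zero noise. Let $\rho\le\rho_\eps$ be the analogous quantity for the components that do not involve $H$. It does not depend on $\eps$ or $\sigma$.

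We work with the data of $\sigma\xi$, and treat the matrices $\Pi,D$ and a number $\nu\in[0,1]$ as free parameters. Put $\mathcal P=\Pi\mathcal P_P+\nu\mathcal P_H$ and $\gamma=\frac74$. By (R3), with the distributions supplied by $\mathbf 1_+\xi$ and $\omega$, we can define
\[
\bPsi=\mathcal P(\mathbf 1_+\Xi e_1)\in\D^{\gamma,-1/2-2\kappa},\qquad\mathbf Y=\mathcal PQ(\bPsi)\in\D^{\gamma,-5\kappa}.
\]
The equation for the remainder, started at a time $t_0\ge0$, is
\begin{equation}\label{e:FP}
\mathbf R=\mathbf R_0+\mathcal P\mathbf 1_{t>t_0}\big(F(\mathbf X)-Q(\bPsi)+D\mathbf X\big),\qquad\mathbf X=\bPsi+\mathbf Y+\mathbf R.
\end{equation}
We denote reconstructions by $\Psi,Y,R,X$, and use two choices of parameters.
\begin{itemize}
\item In the \emph{regularised problem}, $(\Pi,\nu,D)=(\Pi(E),\eps^\kappa,\mu_\eps(\sigma)\Pi(E))$, and $\mathbf R_0$ is the Taylor lift of $e^{-(t-t_0)M_E/\eps^2}e^{(t-t_0)\Delta}R(t_0)$.
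\item In the \emph{limit problem}, $(\Pi,\nu,D)=(\Pi_0,0,\mu\Pi_0)$, and $\mathbf R_0$ is the Taylor lift of $e^{(t-t_0)\Delta}R(t_0)$.
\end{itemize}
In both cases $R(0)=ae_0$, and the norm of $\mathbf R_0$ in $\D^{\gamma,-\kappa}$ is $O(\|R(t_0)\|_\infty)$.

\begin{lemma}\label{l:local}
There exist $c,m>0$ with the following property. Suppose that $L\ge1$ bounds the data, $\Pi$, $D$ and $\|R(t_0)\|_\infty$. Then \eqref{e:FP} has a unique solution on $[t_0,t_0+cL^{-m}]$, with $\|R\|_\infty\lesssim L$. In the supremum norm, $R$ is locally Lipschitz in the data, the parameters and $\mathbf R_0$, where $\mathbf R_0$ is measured in $\D^{\gamma,-\kappa}$ and in $L^\infty$. It is differentiable in $D$, with a derivative that is continuous in all these arguments.
\end{lemma}

\begin{proof}
Let $\mathbf R\in\D^{\gamma,-\kappa}$ take values in a function-like sector. The most singular terms in the bracket of \eqref{e:FP} are $\bPsi^3$, $\bPsi\partial\mathbf Y$ and $\mathbf Y\partial\bPsi$. By (R3), the bracket lies in $\D^{1/4-2\kappa,-3/2-7\kappa}$, in a sector of regularity $-\frac32-7\kappa>-2$. Its image under $\mathcal P$ is thus function-like and lies in $\D^{\gamma,1/4}$, with a factor $T^{1/10}$ on an interval of length $T$. This norm controls the supremum norm of the reconstruction. All bounds are polynomial in $L$, so the contraction principle gives the first claims. The pair $(\mathbf R,\partial_D\mathbf R)$ solves a system of the same form, which gives the last one.
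\end{proof}

As in \cite[Prop.~7.11]{Hai}, local solutions can be glued until $R$ becomes unbounded. The solution of the limit problem has the form $X=A^{\sigma,\mu}e_0$ and involves only the light data. By (R2), $A^{1,\mu}$ is the limit of the solutions of \eqref{e:moll}, so it agrees with $A^\mu$ as long as both exist. We let $T_\star$ be the first time at which, for $\sigma=1$ and $\mu=\check C$, either $A^\mu$ explodes or $R$ becomes unbounded.

The next lemma is a version of the construction of the flow in \cite{CC,CCHS3}. We apply it with $\psi_0=\Psi^0(t)$ and $y_0=Y^0(t)+R^0(t)$.

\begin{lemma}\label{l:flow}
Let $\psi(s)=e^{s\Delta}\psi_0$, and let $\tilde\omega$ vanish for $s<0$ and equal $Q(\psi)$ for $s>0$. Suppose that $L\ge1$ bounds $\psi_0$ in $\C^{-1/2-2\kappa}$, $y_0$ in $\C^{-5\kappa}$ and $\tilde\omega$ in $\C^{-2-4\kappa}$. Then the flow started from $\psi_0+y_0$ can be defined for $0<s\le cL^{-m}$. Its value in $\C^1$ at time $s$ is locally Lipschitz in $(\psi_0,y_0,\tilde\omega)$ and smooth in $y_0$. For smooth data with $\tilde\omega=\mathbf 1_{s>0}Q(\psi)$, it is the classical flow.
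\end{lemma}

\begin{proof}
Put $\|u\|_\beta=\sup_ss^\beta(\|u(s)\|_\infty+s^{1/2}\|\partial u(s)\|_\infty)$, so that $\|\psi\|_{1/4+\kappa}\lesssim L$. Let $w=e^{s\Delta}y_0+P*\tilde\omega$. Split the convolution smoothly into times smaller than $3s/4$ and times larger than $s/2$. On the first part, $\tilde\omega$ is tested at scale $\sqrt s$. On the second, we use the pointwise bound on $Q(\psi)$. This gives $\|w\|_{3\kappa}\lesssim L^2$.

We write the solution as $\psi+w+v$, where $v=P*(\N(\psi+w+v)-Q(\psi))$. For $\|v\|_0\le1$, the argument of the convolution is $O(L^6s^{-3/4-4\kappa})$, and it satisfies the corresponding Lipschitz bound. The map is therefore a contraction for $\|\cdot\|_0$ on an interval of length $cL^{-m}$.
\end{proof}

For $A^{1,\mu}(t)$, this flow agrees with that of Theorem~\ref{t:known}, since both are limits of the classical flows started from the solution of \eqref{e:moll}.

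\begin{proposition}\label{p:compare}
There exist $c,m>0$ such that the following holds. Let $\sigma\in(0,1]$, and suppose that $L\ge1$ bounds $\sigma\rho_\eps$, $|\mu|$, $|\mu_\eps(\sigma)|$ and $\|a\|_\infty$. Set $d=\eps^\kappa+|\mu_\eps(\sigma)-\mu|$. If $t,s\le cL^{-m}$, then the solution $A^\eps$ of \eqref{e:system} and $A^{\sigma,\mu}$ exist up to time $t$, their flows exist up to time $s$, and
\[
\|A^\eps(t)-A^{\sigma,\mu}(t)\|_{\C^{-1/2-2\kappa}}+\|\F_sA^\eps(t)-\F_sA^{\sigma,\mu}(t)\|_{\C^1}\lesssim_{L,t,s}d.
\]
The restriction on $t$ can be dropped if the remainder of the limit problem is bounded by $L$ on $[0,t]$ and $d$ is small enough, depending on $L$ and $t$.
\end{proposition}

\begin{proof}
The two problems are posed on the same data. Since $|\Pi(E)-\Pi_0|\lesssim\eps^{1/2}$, their parameters differ by $O(d)$. Moreover,
\[
(e^{-sM_E}-1)e_0=(e^{-sM_E}-1)(\Pi_0-\Pi(E))e_0,
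\]
so the terms $\mathbf R_0$ differ by $O(\eps^{1/2})$ plus a multiple of the difference of the values $R(t_0)$. Applying Lemma~\ref{l:local} finitely many times, and then Lemma~\ref{l:flow}, proves the claim with the regularised problem in place of \eqref{e:system}.

It remains to identify the two, with $\eps$ fixed. For $\delta>0$, take the data of $\sigma\xi^\delta$ and
\[
D^\delta=\mu_\eps\Pi(E)+C(E,\sigma)-C^\delta(E,\sigma).
\]
By (R2) and \eqref{e:rewritten}, the reconstruction $X^\delta$ solves \eqref{e:system} driven by $\xi^\delta$. Along a sequence $\delta\to0$, the data converge almost surely and $D^\delta\to D$. Hence $X^\delta$ converges to the solution of the regularised problem, and $R^\delta$ stays bounded on $[0,t]$.

Let $k\in\{0,n\}$. Since $k\ne1$, the kernel $P^E_{k1}$ is regularising of order $4-\kappa$ by \eqref{e:kernel}. Thus $\Psi^{\delta,k}$ and its gradient are bounded uniformly in $\delta$. The same bound on the kernels shows that the terms $l\ne k$ in
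\[
Y^{\delta,k}=\sum_lP^E_{kl}*Q^l(\Psi^\delta)
\]
are bounded. So is the term $l=k$, since it only involves $\Psi^{\delta,0}$ and $\Psi^{\delta,k}$. Consequently $A^\delta$ and $\Phi_n^\delta$ are bounded uniformly in $\delta$. By Lemma~\ref{l:classical}, the solution of \eqref{e:system} exists on $[0,t]$ and is the limit of $X^\delta$ in $\mathcal E$. Passing to the limit in the last claim of Lemma~\ref{l:flow} identifies the flows as well.
\end{proof}

\section{Symmetry properties of the solution map}\label{s:sym}

\subsection{Gauge covariance of the approximation}

The following coupling makes rigorous, for \eqref{e:system}, the formal argument of \cite{CCHS2}.

\begin{proposition}\label{p:cov}
Fix $\eps$ and $\sigma$, and let $a$ and $g_0$ be smooth. There is a white noise $\bar\xi$ such that the solution $\bar A$ of \eqref{e:system} with noise $\bar\xi$ and initial condition $a^{g_0}$ is gauge equivalent to $A^\eps$ until one of them explodes.
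\end{proposition}

\begin{proof}
Write $A=A^\eps$. Set $A_0=\partial_jA_j$ and $\nabla_\alpha=\partial_\alpha+[A_\alpha,\cdot\,]$ for $\alpha\in\{0,\dots,3\}$, with $\partial_0=\partial_t$, and let $F^A_{\alpha\beta}$ be the curvature. Expanding the brackets shows that
\[
\partial_tA_i-\Delta A_i-\N(A)_i=F^A_{0i}-\nabla_jF^A_{ji},\qquad\mathcal L_A=\nabla_0-\nabla_j\nabla_j.
\]
In this form, \eqref{e:system} is covariant under time-dependent gauge transformations, which act on $\Phi_k$ and $\xi$ by $\Ad_g$. With $h_j=(\partial_jg)g^{-1}$, the relation $A_0=\partial_jA_j$ is preserved if
\[
(\partial_tg)g^{-1}=\partial_jh_j+[\Ad_gA_j,h_j],\qquad g(0)=g_0.
\]
This semilinear heat equation has an adapted maximal solution in $\C^{7/2}$, with $\partial_tg$ continuous in $\C^{3/2}$. All products in the transformation rules are then classically defined, and there is no It\^o correction since $g$ has finite variation in time.

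Set $\bar\xi=\Ad_g\xi$ on the time interval on which $g$ exists, and $\bar\xi=\xi$ otherwise. As $\Ad_g$ is adapted and orthogonal, $\bar\xi$ is a white noise. By uniqueness, $\bar A=A^g$ on that interval. Finally, $\partial_jg=gA_j-\bar A_jg$, so $g$ stays bounded in $\C^{7/2}$ as long as $A$ and $\bar A$ exist.
\end{proof}

Without noise, the same argument shows that $\F_s$ preserves gauge equivalence. Let $O^\eps_a=W_\ell(\F_sA^\eps(t))$ for the initial condition $a$. Let $\Omega$ be an event, determined by the noise, on which the solutions and flows for both $a$ and $a^{g_0}$ exist. Intersecting $\Omega$ with the corresponding event for $\bar\xi$, we obtain
\begin{equation}\label{e:Ward}
\big|\E\,\mathbf 1_\Omega\big(O^\eps_{a^{g_0}}-O^\eps_a\big)\big|\le2N\,\mathbf P(\Omega^c).
\end{equation}

\subsection{Injectivity in the mass}

Choose $B\in\g\setminus\{0\}$ with $\exp B=1$. The function $\varphi(b)=\operatorname{Re}\operatorname{Tr}\exp(bB)$ is $1$-periodic and not constant, so we can fix $b$ with $\varphi'(b)>0$. The connections
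\[
a_0=bB\,dx^1,\qquad a_1=(b+1)B\,dx^1
\]
are gauge equivalent through $g_0(x)=\exp(-x^1B)$. Let $\ell$ wind once around the first axis. Fix $t,s>0$ so small that Proposition~\ref{p:compare} applies to $a_0$ and $a_1$ whenever $\sigma\rho_\eps$, $|\mu|$ and $|\mu_\eps(\sigma)|$ are at most $1$. Write $O_a(\sigma,\mu)=W_\ell(\F_sA^{\sigma,\mu}(t))$ and, for $r\in(0,1]$, set
\[
\mathcal W(\sigma,\mu)=\operatorname{Re}\E\,\mathbf 1_{\{\sigma\rho\le r\}}\big(O_{a_1}(\sigma,\mu)-O_{a_0}(\sigma,\mu)\big).
\]
This function does not depend on $\eps$.

\begin{lemma}\label{l:inj}
There exist $r,\sigma_0,c_0>0$ and $\mu_0\in(0,\frac12)$ such that $\partial_\mu\mathcal W\ge c_0$ for $\sigma\le\sigma_0$ and $|\mu|\le\mu_0$. Furthermore, $\mathcal W(\sigma,0)\to0$ as $\sigma\to0$.
\end{lemma}

\begin{proof}
Without noise, the solution started from $a_i$ is $e^{\mu t}a_i$, and it is a fixed point of the flow. The real part of $O_{a_1}-O_{a_0}$ then equals
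\[
\varphi(e^{\mu t}(b+1))-\varphi(e^{\mu t}b).
\]
At $\mu=0$ this vanishes, and its derivative is $t\varphi'(b)>0$. By Lemmas~\ref{l:local} and~\ref{l:flow}, the observables and their derivatives in $\mu$ are continuous in the data and in $\mu$. The derivative is therefore at least $2c_0=t\varphi'(b)/2$ if $\sigma\rho\le r$ and $|\mu|\le\mu_0$, for $r$ and $\mu_0$ small. Choose $\sigma_0\le1$ with $\mathbf P(\sigma_0\rho\le r)\ge\frac12$. The last claim follows by dominated convergence.
\end{proof}

\subsection{Convergence of the mass}

\begin{proposition}\label{p:mass}
The limit $\mu_\star=\lim_{\eps\to0}\mu_\eps(1)$ exists and is finite.
\end{proposition}

\begin{proof}
Suppose that $\sigma\le\sigma_0$ and $|p_\eps(\sigma)|\le\mu_0$. By \eqref{e:Taylor}, $|\mu_\eps(\sigma)|\le1$ for $\eps$ small. On the event $\Omega=\{\sigma\rho_\eps\le r\}$, Proposition~\ref{p:compare} gives
\[
|O^\eps_{a_i}-O_{a_i}(\sigma,p_\eps(\sigma))|\lesssim\eps^\kappa.
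\]
This event is contained in $\{\sigma\rho\le r\}$, and $\mathbf P(\Omega^c)\lesssim\sigma^{24}$ by Lemma~\ref{l:data}. Combining this with \eqref{e:Ward}, we find that
\begin{equation}\label{e:key}
|\mathcal W(\sigma,p_\eps(\sigma))|\le C(\eps^\kappa+\sigma^{24})\qquad\text{whenever }\sigma\le\sigma_0,\ |p_\eps(\sigma)|\le\mu_0.
\end{equation}

We first show that $p_\eps$ is bounded. By Lemma~\ref{l:inj}, there exist $\sigma_1\in(0,\sigma_0]$ and $\eps_1>0$ such that
\[
|\mathcal W(\sigma,\pm\mu_0)|\ge c_0\mu_0-|\mathcal W(\sigma,0)|>C(\eps^\kappa+\sigma^{24})
\]
for $\sigma\le\sigma_1$ and $\eps\le\eps_1$. In view of \eqref{e:key}, $p_\eps$ cannot take the values $\pm\mu_0$ on $[0,\sigma_1]$. Since $p_\eps(0)=0$, it follows that $|p_\eps|<\mu_0$ on this interval. The degree of $p_\eps$ is at most $23$, so its coefficients are bounded.

Now let $p$ and $\bar p$ be two accumulation points. By \eqref{e:key} and Lemma~\ref{l:inj},
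\[
c_0|p(\sigma)-\bar p(\sigma)|\le2C\sigma^{24}\qquad\text{on }[0,\sigma_1].
\]
As $p-\bar p$ has degree at most $23$, it vanishes. Hence $p_\eps$ converges, and so does $\mu_\eps(1)$ by \eqref{e:Taylor}.
\end{proof}

\section{Proof of the main result}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Part 1 follows from Lemma~\ref{l:classical} and Proposition~\ref{p:cov}. For the rest, take $\sigma=1$ and $\kappa$ so small that $\alpha<-\frac12-2\kappa$.

The family $\rho_\eps$ is tight, and $\mu_\eps(1)\to\mu_\star$. Proposition~\ref{p:compare} therefore proves part 2 with $\mu_\star$ in place of $\check C$. It also proves part 3 for short flow times, again with $\mu_\star$ in place of $\check C$. Longer flow times follow from the continuity of the flow on $\C^1$. It remains to show that $\mu_\star=\check C$.

Suppose not, and take $c,\beta,\ell,g$ and $a=a^{(t)}$ as in \eqref{e:CS}, with $\mu=\mu_\star$. The connections $a$ and $a^g$ are bounded in $\C^3$ uniformly in $t$. Put
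\[
s=t^\beta,\qquad u=t\vee s,\qquad\Omega=\{\rho_\eps\le u^{-1/(2m)}\}.
\]
For $t$ small, Proposition~\ref{p:compare} applies on $\Omega$ with $L=u^{-1/(2m)}$. By Lemma~\ref{l:data}, $\mathbf P(\Omega^c)\lesssim u^k$ for every $k$, uniformly in $\eps$ and $t$. At fixed $t$, \eqref{e:Ward} thus gives
\[
\limsup_{\eps\to0}\big|\E\,\mathbf 1_\Omega\big(O_{a^g}(1,\mu_\star)-O_a(1,\mu_\star)\big)\big|\lesssim u^k.
\]
On $\Omega$, these observables coincide with those in \eqref{e:CS}, unless $A^{\mu_\star}$ explodes before time $t$. That event has probability $O(t^k)$. Since $|W_\ell|\le N$, the left hand side of \eqref{e:CS} is $O(u^k)$ for every $k$. For $k$ large and $t$ small, this contradicts \eqref{e:CS}.
\end{proof}

\section{Estimates on Feynman integrals}\label{s:Feyn}

\subsection{The counterterm}\label{s:counter}

\begin{proof}[Proof of Lemma~\ref{l:counter}]
The BPHZ character is multilinear in the kernels. We may therefore label each edge by an entry $(k,l)$ of $K^E$, meaning that it feeds the right hand side of equation $l$ into an argument $X^k$. All degrees below are evaluated at $\kappa=0$, so the trees to be considered have degree at most $0$.

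\emph{Form of the counterterm.} Give weight $1$ to $X$ and to spatial derivatives, and weight $2$ to time derivatives. Then $F$ is homogeneous of weight $3$. Suppose that $\tau$ has $\mathsf n$ noises and $\mathsf l$ vertices coming from $DX$. By induction, $\Upsilon[\tau]$ is homogeneous of a weight $w$ given by
\[
\deg\tau=\tfrac12\mathsf n+w+2\mathsf l-3.
\]
By Gaussianity, $c(\tau)=0$ unless $\mathsf n$ is even. By the reflection $x\mapsto-x$, also $c(\tau)=0$ unless the total number of spatial derivatives and spatial polynomial decorations in $\tau$ is even. For even $\mathsf n$, this number has the parity of $\deg\tau-\mathsf n/2$, so $w$ must be odd.

This leaves $w=1$, $\mathsf l=0$, and either $\mathsf n=2$ with degree $-1$, or $\mathsf n=4$ with degree $0$. Such trees carry no polynomial decoration, since that would force $w\ge2$ or $\Upsilon[\tau]=0$. The counterterm is thus linear in $X$ and independent of $D$. It commutes with $\Ad_G$ and with signed permutations. Since $\g$ is simple, only scalars commute with these actions on $\g^3$, which gives the stated form.

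\emph{Reduction to expectations.} Let $\mathsf g(\tau)$ be the expectation at the origin of the canonical lift of $\tau$. It vanishes on noiseless trees with at least one edge, because the kernels annihilate polynomials. The formula for the BPHZ character in \cite[Sec.~6]{BHZ} then gives $c(\tau)=-\mathsf g(\tau)$ for $\mathsf n=2$. For $\mathsf n=4$, it shows that $c(\tau)+\mathsf g(\tau)$ is a linear combination of products $\mathsf g(\tau_1)\mathsf g(\tau_2)$. Here $\tau_1$ is a subtree with two noises and non-positive degree, possibly with polynomial decorations, and $\tau_2$ is the contracted tree.

By parity, only $\deg\tau_1=-1$ and $\deg\tau_2=1$ contribute. If $\tau_1$ is decorated, it is the tree $X^{\mathbf m}\mathcal I(\Xi)\partial\mathcal I(\Xi)$ with the monomial at its root, and $\mathsf g(\tau_1)=0$. We may therefore assume that neither tree is decorated.

\emph{Power counting.} By Wick's formula, each $\mathsf g$ is a sum over graphs obtained by gluing the noises in pairs. We integrate over loop momenta in $\R\times2\pi\mathbf Z^3$. Each pair contributes a bounded factor, which tends to $1$ as $\delta\to0$. By \eqref{e:Fourier}, each edge contributes $O(\langle q\rangle^{-2})$, or $O(\langle q\rangle^{-1})$ if it is differentiated. We call $2$ or $1$ the exponent of the edge. The exponents add up to the degree of the tree plus $\frac52\mathsf n$. A bridge carries zero momentum, so graphs with a bridge vanish.

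For $\tau_2$ there is one loop, of exponent $6>5$, and the integral is $O(1)$. For $\tau$ and $\tau_1$ we use two observations.
\begin{enumerate}
\item \emph{Every cycle contains an off-diagonal edge.} At a vertex of the cycle closest to the root, both of its edges are incoming. Each $F^l$ is at most linear in $(\Phi_1,\dots,\Phi_n)$, so one of them has a label $(0,l)$. If $l=0$, it comes from a vertex of type $F^0$, all of whose incoming edges have first label $0$. We continue along the cycle away from the root. Since we must reach a noise, and the noise only enters equation $1$, we meet an edge $(0,l)$ with $l\ne0$.

\item \emph{If $\mathsf n=4$ and there is no bridge, every cycle has exponent at least $4$.} A cycle through $i$ nonlinear vertices and $j\ge1$ glued pairs has $i+j$ edges, of which at most $i$ are differentiated. Its exponent is at least $i+2j$. It can equal $3$ only if both arguments of a quadratic vertex are glued together. The edge leaving that vertex would then be a bridge.
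\end{enumerate}
By the first observation and \eqref{e:Fourier}, the exponent of any cycle can be raised by $\theta\in[0,2]$ at the cost of a factor $\eps^{-\theta}$. For two noises and degree $-1$, there is one loop of exponent $4$, and we take $\theta=\frac32$.

For four noises, the total exponent is $10$ and the graph has one of two shapes. It may consist of two cycles with a common vertex. Their exponents are then $(4,6)$ or $(5,5)$, and we raise them by $(\frac32,0)$ or $(\frac34,\frac34)$ respectively. Otherwise it consists of three chains between two vertices, with exponents $1\le b_1\le b_2\le b_3$ and momenta summing to zero. The integral
\[
\iint\langle q_1\rangle^{-b_1}\langle q_2\rangle^{-b_2}\langle q_1+q_2\rangle^{-b_3}\,dq_1\,dq_2
\]
converges if $b_i+b_j>5$ for all $i\ne j$ and $b_1+b_2+b_3>10$. To see this, split according to which momentum is the smallest, the other two being comparable. In our case $b_2\le4$, so that $b_1+b_3\ge6$ and $b_2+b_3\ge6$, while $b_1+b_2\ge4$. It is therefore enough to raise the cycle formed by the first two chains by $\frac32$.

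In every case the integrand is dominated, uniformly in $\delta$ and $E$, by a function whose integral is $O(\eps^{-3/2})$. Dominated convergence gives the limit, its bound and its holomorphy.
\end{proof}

\subsection{The data}\label{s:data}

\begin{proof}[Proof of Lemma~\ref{l:data}]
For the model this is (R1), and for $\mathbf 1_+\xi$ it is standard. The kernels $P_i$ have the form $f(t)P$ with $|f(t)|\lesssim t^{-\kappa/2}$. Consider the covariance of $\Psi_1(z)$ and $\Psi_2(z')$, with $j\le2$ spatial derivatives in total. By the semigroup property, it is bounded by a multiple of
\[
\int_0^\infty u^{-\kappa}(u+|z-z'|^2)^{-(3+j)/2}\,du\lesssim|z-z'|^{-1-j-2\kappa}.
\]
The same bound holds for the fields $e^{s\Delta}\Psi_i(t)$, as functions of $(s,x)$. If the two noises are shifted relative to each other by $y$, it holds with $z-z'-y$ in place of $z-z'$. Averaging over $y$ shows that it holds for $\xi^\delta$, uniformly in $\delta$. In particular, $\Psi_i(t)$ tested at scale $\lambda$ has $L^2$ norm $O(\lambda^{-1/2-\kappa})$.

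The fields $\omega$ and $\tilde\omega$ are centred, by the reflection $x\mapsto-x$. Wick's formula and the parabolic Hardy--Littlewood--Sobolev inequality give
\[
\E|\omega(\phi)|^2\lesssim\iint\frac{|\phi(z)||\phi(z')|}{|z-z'|^{4+4\kappa}}\,dz\,dz'\lesssim\|\phi\|_{L^p}^2,\qquad p=\frac5{3-2\kappa},
\]
and likewise for $\tilde\omega$. For a space-time test function at scale $\lambda$, this norm is $O(\lambda^{-2-2\kappa})$. Testing $Y(t)$ against a spatial test function $\phi^\lambda$ amounts to taking $\phi(t-u,\cdot)=f(u)e^{u\Delta}\phi^\lambda$. In this case
\[
\|\phi\|_{L^p}^p\lesssim\int_0^\infty u^{-\kappa p/2}(\lambda+\sqrt u)^{-3(p-1)}\,du\lesssim\lambda^{-3\kappa p}.
\]
Equivalence of moments in a Wiener chaos and Kolmogorov's criterion now give the moment bounds, in spaces slightly better than claimed.

The covariances, including those between different values of $\delta$, converge off the diagonal. By dominated convergence, every tested quantity is Cauchy in $L^2$. Together with the uniform bounds in the better spaces, this gives convergence in the stated norms.
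\end{proof}

\end{document}
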